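\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\ap}{\mathfrak a^+}

\title[A law of large numbers in Cayley graphs of \(\SL_3(\Z)\)]
{The condition number obeys\\ a law of large numbers\\
in every Cayley graph of \(\SL_3(\Z)\)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Give \(\SL_3(\Z)\), or any finitely generated, discrete, Zariski dense subgroup
of \(\SL_3(\R)\), an arbitrary word metric. For a uniform element \(g\) of the
ball of radius \(n\), the ratio \(\log(\|g\|\|g^{-1}\|)/n\) concentrates
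exponentially fast at a constant. Unless this constant is half the growth rate,
all three singular values obey such a law, with distinct exponents.
\end{abstract}
\maketitle

\section{Introduction}
Let \(\Gamma\) be a subgroup of \(\SL_3(\R)\) with a finite symmetric generating
set \(S\). Write \(|g|\) for word length, \(B_n\) for the ball of radius \(n\),
and \(h=\lim\frac1n\log|B_n|\) for the \emph{growth rate}. The \emph{condition
number} of \(g\) is \(\|g\|\|g^{-1}\|\), the ratio of its extreme singular
values. Furstenberg and Kesten proved a law of large numbers for the logarithm
of the norm of a product of independent random matrices~\cite{FK}. We consider
the corresponding problem for a uniformly chosen element of \(B_n\).

Cantrell and Sert solved this problem for linear representations of hyperbolic
groups~\cite{CS}. Their large deviation estimates answer a question of
Kaimanovich, Kapovich and Schupp~\cite{KKS}. Gekhtman, Taylor and Tiozzo proved
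counting central limit theorems for actions on hyperbolic spaces~\cite{GTT}.
These works describe geodesics by a finite automaton. Without an automaton, Ding
and Yang showed that generic elements of an acylindrically hyperbolic group have
at least linear displacement, for every generating set~\cite{DY}.

These results do not cover \(\SL_3(\Z)\). No such automaton is known for it, and
its actions on hyperbolic spaces are elementary~\cite{Haettel}. To our
knowledge, no law of large numbers for singular values was known for any word
metric on a lattice in \(\SL_3(\R)\). We prove one for all of these metrics.

\begin{theorem}\label{thm:main}
Let \(\Gamma\) be a discrete Zariski dense subgroup of \(\SL_3(\R)\) with a
finite symmetric generating set. There is \(\chi\ge h/2>0\) such that, for each
\(\eps>0\), some \(c>0\) and all large \(n\),
\[
 \#\bigl\{g\in B_n:\ \bigl|\log(\|g\|\|g^{-1}\|)-\chi n\bigr|>\eps n\bigr\}
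 \le e^{-cn}|B_n|.
\]
If \(\chi>h/2\), the same bound holds for the set of \(g\in B_n\) whose vector
of logarithmic singular values is farther than \(\eps n\) from
\((\chi n/2,0,-\chi n/2)\). The inequality \(\chi>h/2\) holds whenever
\(\Gamma\) is not a lattice.
\end{theorem}

The first conclusion can fail for reducible groups. Embed a product of two
Schottky groups block diagonally in \(\SL_4(\R)\), and generate it by the union
of their bases. The share of the word length carried by the first factor is then
asymptotically uniform on \([0,1]\), and the normalized logarithm of the
condition number has a nonconstant limit law.

We do not decide whether a lattice can have \(\chi=h/2\). In that case the
theorem concerns the condition number only. Over \(\mathbb F_q((t))\) the
equality does occur, for the groups of~\cite{CMSZ} acting simply transitively on
the vertices of the building, and their individual singular values do not
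concentrate.

The proof glues words typical for two measures of maximal entropy and counts the
possible gluing times. This technique is due to Pavlov~\cite{Pavlov}, and Lin
and Tian applied it to return branches of surface diffeomorphisms~\cite{LT}. In
rank two the product need not determine the gluing time. We use the Furstenberg
set estimate of Ren and Wang~\cite{RW} to show that a large ambiguity forces
\(\chi=h/2\). For related rigidity of diagonal actions, see \cite{EK,FL}.

\subsection*{Organization of this paper}
Section~\ref{sec:aligned} treats products without cancellation, and
Section~\ref{sec:measures} shows that cancellation is rare along geodesic words.
Section~\ref{sec:flags} studies elements with many parallel, nearly geodesic
representatives. Section~\ref{sec:count} produces such elements from two
different Lyapunov vectors and deduces the theorem.

\section{Aligned products}\label{sec:aligned}

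From now on \(\Gamma\) is as in Theorem~\ref{thm:main}, so \(h>0\) by the Tits
alternative. The letters \(c,C\) denote positive constants that may change from
line to line. Put \(a(g)=\log\|g\|\), \(b(g)=\log\|g^{-1}\|\) and
\[
 \kappa(g)=(\alpha(g),\beta(g))=\bigl(2a(g)-b(g),\,2b(g)-a(g)\bigr).
\]
The coordinates of \(\kappa(g)\) are the logarithmic gaps between consecutive
singular values, so \(\kappa(g)\in\ap=[0,\infty)^2\). We also regard
\(a,b,\alpha,\beta\) as linear forms on \(\R^2\), and set
\[
 J=2(a+b)=2(\alpha+\beta),\qquad
 D(v)=\operatorname{diag}\bigl(e^{a(v)},e^{b(v)-a(v)},e^{-b(v)}\bigr).
\]
Fix decompositions \(g=k_gD(\kappa(g))k'_g\) with \(k_g,k_g'\in\mathrm{SO}(3)\).
The \emph{flag} of \(g\) consists of the projective point \(p(g)=k_g[e_1]\) and
the projective line \(\ell(g)=k_g[e_1,e_2]\). The \emph{duality}
\(g\mapsto g^*=(g^{\mathsf T})^{-1}\) exchanges \(a\) with \(b\), \(\alpha\)
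with \(\beta\), and points with lines. The formula for Haar measure in these
coordinates and the discreteness of \(\Gamma\) give
\begin{equation}\label{eq:volume}
 \#\{g\in\Gamma:|\kappa(g)-v|\le1\}\le Ce^{J(v)}.
\end{equation}

A pair \((y,z)\) is \emph{\(t\)-aligned} if
\[
 a(yz)\ge a(y)+a(z)-t,\qquad b(yz)\ge b(y)+b(z)-t.
\]
Up to a constant factor in \(t\), this says that
\(|\kappa(yz)-\kappa(y)-\kappa(z)|\le t\). By subadditivity, if both
multiplications in one bracketing of a triple product are \(t\)-aligned, then
both multiplications in the other are \(2t\)-aligned.

The next two lemmas are forms of Quint's generic product~\cite{Quint1}, which
builds on work of Abels, Margulis and Soifer~\cite{AMS}.

\begin{lemma}\label{lem:flat}
If \((y,z)\) is \(t\)-aligned and \(x=yz\), then \(y=k_xD(\kappa(y))V\) with
\(\|V^{\pm1}\|\le9e^{4t}\). Consequently, given \(x\in\Gamma\) and
\(v\in\R^2\), at most \(Ce^{Ct}\) elements \(y\in\Gamma\) with
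\(|\kappa(y)-v|\le t\) occur in a \(t\)-aligned factorization \(x=yz\).
\end{lemma}

\begin{proof}
After multiplying by rotations, assume \(x=D(\kappa(x))\). Let \(r_i\) be the
rows of \(y\) and \(\sigma_1\ge\sigma_2\ge\sigma_3\) its singular values. Then
\(|r_1|\le\sigma_1\) and \(|r_3|\le\|z^{-1}\|/\|x^{-1}\|\le e^t\sigma_3\).
Alignment also gives \(|r_1z|\ge e^{-t}\sigma_1\|z\|\), hence
\(|r_1|\ge e^{-t}\sigma_1\). Write \(r_2=\theta r_1+r\) with \(r\perp r_1\).
Then \(|r|\le\sigma_1\sigma_2/|r_1|\le e^t\sigma_2\). Since
\(r_2z\perp r_1z\), we have \(|\theta||r_1z|\le|r|\|z\|\), so
\(|\theta r_1|\le e^t|r|\). Thus \(|r_2|\le2e^{2t}\sigma_2\). It follows that
\(\|V\|\le3e^{2t}\), and \(\|V^{-1}\|\le\|V\|^2\).

Any two elements \(y,y'\) as in the second assertion therefore satisfy
\(\|y^{-1}y'\|\le Ce^{Ct}\). Now apply \eqref{eq:volume}.
\end{proof}

\begin{lemma}\label{lem:connect}
There is a finite set \(F\subset\Gamma\) such that, for any nonzero real
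\(3\times3\) matrices \(P_1,Q_1,\ldots,P_4,Q_4\), some \(f\in F\) satisfies
\begin{align*}
 \|P_ifQ_i\|&\ge c\|P_i\|\|Q_i\|\quad(i=1,2),\\
 \|P_if^*Q_i\|&\ge c\|P_i\|\|Q_i\|\quad(i=3,4).
\end{align*}
In particular, for all \(y,z\), some \(f\in F\) makes both \((y,fz)\) and
\((yf,z)\) \(C\)-aligned.
\end{lemma}

\begin{proof}
Normalize the eight matrices to have norm one. Each of the four products
vanishes on a proper Zariski closed subset of the irreducible variety \(\SL_3\).
Some \(f\in\Gamma\) avoids all four subsets. The same \(f\) works for nearby
tuples, and the space of tuples is compact.
\end{proof}

Define the \emph{weight} of \(E\subset\Gamma\) by
\(m(E)=\sum_{g\in E}e^{-h|g|}\). The series
\(\mathcal P(t)=\sum_{g\in\Gamma}e^{-t|g|}\) converges for \(t>h\).

\begin{lemma}\label{lem:weight}
Let \(E\subset\Gamma\) and \(f\colon E\times\Gamma\to F\). If every element of
\(\Gamma\) has the form \(g\,f(g,z)\,z\) for at most \(K\) values of \(g\), then
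\(m(E)\le CK\). In particular, \(m(B_n)\le Cn^2\) for \(n\ge1\).
\end{lemma}

\begin{proof}
For \(h<t<h+1\), summing over \((g,z)\) gives
\[
 c\sum_{g\in E}e^{-t|g|}\,\mathcal P(t)\le K|F|\,\mathcal P(t).
\]
Cancel \(\mathcal P(t)\) and let \(t\downarrow h\). By Lemmas~\ref{lem:flat}
and~\ref{lem:connect}, this applies with bounded \(K\) when \(\kappa(E)\) lies
in a unit square. The set \(\kappa(B_n)\) is covered by \(Cn^2\) such squares.
\end{proof}

\section{Measures of maximal entropy on geodesic words}\label{sec:measures}

Order \(S\), and identify each element of \(\Gamma\) with its lexicographically
least geodesic word. Subwords of these words are again of this kind. Let
\(\Sigma_n\) be the sphere of radius \(n\). Submultiplicativity gives
\(e^{hn}\le|\Sigma_n|\le e^{hn+o(n)}\).

As in Furstenberg and Kifer~\cite{FKifer}, we add a projective coordinate. Let
\(\Omega\) consist of the pairs \((\omega,\xi)\), where all finite subwords of
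\(\omega\in S^{\Z}\) are chosen words and \(\xi\) is a unit row vector up to
sign. Let \(T\) shift \(\omega\) and replace \(\xi\) by
\(\xi\omega_0/\|\xi\omega_0\|\). For a \(T\)-invariant probability \(\nu\), put
\[
 g_n=\omega_0\cdots\omega_{n-1},\qquad \varphi=\log\|\xi\omega_0\|,\qquad
 \lambda(\nu)=\lim_{n\to\infty}\frac1n\int\kappa(g_n)\,d\nu.
\]

Let \(\mathcal F\) be the \(\sigma\)-algebra generated by \(\xi\) and the
\(\omega_i\) with \(i<0\). Then \(H_\nu(\omega_0\mid\mathcal F)\le h\). We call
\(\nu\) \emph{maximal} if it is ergodic and equality holds. The
\(\sigma\)-algebras \(T^{-n}\mathcal F\) increase to the Borel
\(\sigma\)-algebra, so \(\mathcal F\) contains the invariant sets modulo
\(\nu\). Hence this conditional entropy is the average of its values on the
ergodic components.

\begin{lemma}\label{lem:limit}
Suppose that \(A_n\subset\Sigma_n\) and \(|A_n|\ge e^{hn-o(n)}\) along a
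sequence of \(n\). Let \(g\) be uniform in \(A_n\), and let \(\xi_n\) be unit
row vectors. There is an invariant probability \(\mu\), almost all of whose
ergodic components are maximal, such that along a subsequence
\[
 \frac1n\mathbb E\log\|\xi_ng\|\to\int\varphi\,d\mu,\qquad
 \limsup\frac1n\mathbb E\,a(g)\le a(\lambda(\mu)).
\]
\end{lemma}

\begin{proof}
Place \(g\) at the coordinates \(0,\ldots,n-1\), fill the others with a fixed
letter, and take \(\xi=\xi_n\). Average the laws of the first \(n\) iterates of
this pair, and let \(\mu\) be a weak limit. It is invariant and carried by
\(\Omega\). The first limit follows by telescoping. For the second, split \(g\)
into blocks of length \(k\), average over their offset, and let
\(k\to\infty\) after \(n\).

The quantity \(H(\omega_0\mid\xi,\omega_{-1},\ldots,\omega_{-k})\) is a concave
upper semicontinuous function of the measure, being the infimum of the cross
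entropies of continuous positive kernels. For the \(i\)th iterate it is at least
the entropy of the \((i+1)\)st letter of \(g\) given the preceding letters.
These entropies sum to \(\log|A_n|\). Letting \(n\) and then \(k\) tend to
infinity gives \(H_\mu(\omega_0\mid\mathcal F)\ge h\).
\end{proof}

For maximal \(\nu\) the chain rule gives \(H_\nu(g_n\mid\xi)\ge nh\). Suppose an
event has probability \(1-o(1)\) and allows at most \(K\) values of \(g_n\) for
each \(\xi\). Conditioning on whether it occurs gives
\begin{equation}\label{eq:typical}
 K\ge e^{hn-o(n)}.
\end{equation}
Kingman's theorem and \eqref{eq:volume} now show that
\begin{equation}\label{eq:ruelle}
 J(\lambda(\nu))\ge h.
\end{equation}

The following lemma is a counting form of the lower bound for the entropy of
return labels in~\cite[Section~4.1]{LT}.

\begin{lemma}\label{lem:returns}
Let \(\nu\) be maximal and \(\nu(E)>0\). Let \(W_N(\xi)\) consist of the words
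\(g_n(\omega)\) with \(n\ge N\) and \((\omega,\xi)\in E\cap T^{-n}E\). Then
\[
 Z_N:=\sup_\xi\sum_{g\in W_N(\xi)}e^{-(h+1/N)|g|}\ge e^{-4/\nu(E)}N .
\]
\end{lemma}

\begin{proof}
Fix \(N\), let \(k\to\infty\), and put \(n=\lceil4kN/\nu(E)\rceil\). With
probability tending to one, the orbit visits \(E\) more than \(2kN\) times
before time \(n\). By \eqref{eq:typical}, for some \(\xi\) there are
\(e^{hn-o(n)}\) words of length \(n\) realized by such orbits. Fix one orbit for
each word.

Cut the word at the first visit. Then make \(k\) further cuts, each between
\(N+1\) and \(2N\) visits after the preceding one. There are \(N^k\) ways to do
so. Each of the \(k\) middle blocks belongs to some \(W_N(\xi')\), where
\(\xi'\) is determined by \(\xi\) and the earlier blocks. Hence
\[
 N^ke^{hn-o(n)}e^{-(h+1/N)n}\le\mathcal P(h+1/N)^2Z_N^k .
\]
Take \(k\)th roots and pass to the limit.
\end{proof}

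\begin{proposition}\label{prop:top}
Every maximal measure \(\nu\) satisfies \(\int\varphi\,d\nu=a(\lambda(\nu))\).
\end{proposition}

\begin{proof}
Suppose that \(\eta=a(\lambda(\nu))-\int\varphi\,d\nu>0\), and put
\(\theta=a(\lambda(\nu))/\eta\). For a unit row vector \(\xi\), let \(\Pi\) be
the orthogonal projection onto \(\xi^\perp\), and define
\[
 \Delta(g)=a(g)-\log\|\xi g\|,\qquad \Delta^*(g)=b(g)-\log\|\Pi g^*\|.
\]

Apply Oseledets' theorem to the action on row vectors. Let \(V\) be the top
space and \(V'\) the sum of the others. Since \(\eta>0\), we have \(\xi\in V'\)
almost surely. Choose \(E\) of positive measure on which the angle between \(V\)
and \(V'\) is bounded below and the growth rates of \(\xi g_n\), \(g_n\),
\(g_n|_V\) and \(g_n|_{V'}\) converge uniformly. On \(E\cap T^{-n}E\), for large
\(n\), we have \(\|g_n\|\le C\|g_n|_V\|\), and the angle between \(\xi g_n\) and
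\(Vg_n\) is bounded below. Thus there are \(K\) and \(\eps_N\to0\) such that,
for large \(N\), every \(g\in W_N(\xi)\) satisfies
\begin{gather}
 \max_{|\zeta|=1}\|\xi g\times\zeta g\|\ge K^{-1}\|\xi g\|\|g\|,
 \label{eq:transverse}\\
 |a(g)-\theta\Delta(g)|\le\eps_N|g|.\label{eq:slow}
\end{gather}
The left side of \eqref{eq:transverse} equals \(\|\Pi g^*\|\), because
\(\xi g\times\zeta g=(\xi\times\zeta)g^*\). So \eqref{eq:transverse} implies
\[
 \Delta(g)-\Delta^*(g)=\alpha(g)+O(1).
\]

For \(j\in\Z\), let \(E_j\) be the set of \(g\in\Gamma\) satisfying
\eqref{eq:transverse} and \(\lfloor a(g)-\theta\Delta(g)\rfloor=j\). Given
\(g\in E_j\) and \(z\in\Gamma\), apply Lemma~\ref{lem:connect} to the pairs
\((g,z)\), \((\xi g,z)\), \((g^*,z^*)\) and \((\Pi g^*,z^*)\), padding
\(\xi g\) with zero rows. For \(x=gfz\) we obtain
\[
 \Delta(x)=\Delta(g)+O(1),\qquad \Delta^*(x)=\Delta^*(g)+O(1).
\]
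Therefore \(x\) and \(j\) determine both \(a(g)\) and \(\alpha(g)\), and hence
\(\kappa(g)\), up to \(O(1)\). Lemmas~\ref{lem:flat} and~\ref{lem:weight} give
\(m(E_j)\le C\), uniformly in \(j\) and \(\xi\). By \eqref{eq:slow},
\[
 Z_N\le C\sum_{j\in\Z}\exp\Bigl(-\frac{(|j|-1)_+}{\eps_NN}\Bigr)=o(N),
\]
which contradicts Lemma~\ref{lem:returns}.
\end{proof}

\begin{lemma}\label{lem:deviation}
The following statements hold.
\begin{enumerate}
\item For each \(\eps>0\) there is \(c>0\) such that, for large \(n\) and all
unit \(\xi\),
\[
 m\{g\in\Sigma_n:\|\xi g\|\le e^{-\eps n}\|g\|\}\le e^{-cn}.
\]
The same is true with \(g^{-1}\), \(g^*\) or \(g^{\mathsf T}\) inside the norms.
\item If \(A_n\subset\Sigma_n\), \(|A_n|\ge e^{hn-o(n)}\) and
\(\kappa(g)/n\to v\) uniformly on \(A_n\) along a sequence of \(n\), then \(v\)
is an average of vectors \(\lambda(\nu)\) with \(\nu\) maximal.
\end{enumerate}
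\end{lemma}

\begin{proof}
If the estimate in (1) failed, Lemma~\ref{lem:limit} would give \(\mu\) with
\(\int\varphi\,d\mu\le a(\lambda(\mu))-\eps\), contrary to
Proposition~\ref{prop:top}. The variants follow from
\(\Sigma_n^{-1}=\Sigma_n\) and duality.

For (2), the same two results give
\(a(\lambda(\mu))=\int\varphi\,d\mu\le a(v)\le a(\lambda(\mu))\). Repeat the
argument for \(\Gamma^*\) along a further subsequence. The limiting law of
\(\omega\) is unchanged, so \(b(v)=b(\lambda(\mu))\). Thus \(v=\lambda(\mu)\).
\end{proof}

\begin{lemma}\label{lem:straight}
Let \(\nu\) be maximal. There are \(\eps_N\to0\) and sets \(A_N\) of words with
lengths in \([N,N\log^2N]\) such that \(m(A_N)\ge cN\) for large \(N\) and the
following holds. If a word of \(A_N\) is split in two and one part \(g\) has
length \(t\in[N^{1/30},N/2]\), then \(|\kappa(g)-t\lambda(\nu)|\le\eps_Nt\) and
the two parts are \(\eps_Nt\)-aligned.
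\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:returns} to a set on which \(\kappa(g_t)/t\) and
\(\kappa(\omega_{-t}\cdots\omega_{-1})/t\) converge uniformly. This gives the
estimate for \(\kappa\). By Lemma~\ref{lem:weight}, words longer than
\(N\log^2N\) contribute \(o(1)\) to \(Z_N\).

Fix \(z\) and apply Lemma~\ref{lem:deviation}(1) to its extreme singular
vectors. The \(g\in\Sigma_t\) for which \((g,z)\) or \((z,g)\) is not
\(\eps t\)-aligned have weight at most \(4e^{-ct}\). Summing over
\(t\ge N^{1/30}\) and \(z\in B_{N\log^2N}\) shows that the words with such a
splitting have weight \(o(1)\). Remove them, and let \(\eps\) tend to zero
slowly.
\end{proof}

\section{Flags along parallel rays}\label{sec:flags}

In this section \(R\to\infty\) along a sequence. An event is \emph{likely} if
its probability tends to one. We are given vectors \(v_R\in\R^2\) and sets
\(\mathcal X\subset B_{R^C}\) with \(m(\mathcal X)\ge e^{-o(R)}\). Let \(X\) be
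a random element of \(\mathcal X\) with law proportional to \(m\). All error
terms are uniform on \(\mathcal X\).

A \emph{cut} is a factorization \(X=YZ\) in \(\Gamma\), determined by \(X\),
which is \(o(R)\)-aligned and satisfies
\begin{gather*}
 \kappa(Y)=v_R+Ru+o(R),\\ |Y|=L+o(R),\qquad |Z|=|X|-L+o(R).
\end{gather*}
Here the \emph{position} \(u\in\R^2\) is constant, and the \emph{time} \(L\)
depends only on \(R\). By Lemma~\ref{lem:weight}, the possible values of \(X\),
\(Y\) and \(Z\) have total weight at most \(e^{o(R)}\). Each possible pair
satisfies
\begin{equation}\label{eq:product}
 \Pr(Y=y,\ Z=z)=e^{o(R)}m(y)m(z).
\end{equation}

The \emph{frame} of the cut is \(U=Y^{-1}k_XD(v_R+Ru)\). Lemma~\ref{lem:flat}
gives \(\|U^{\pm1}\|\le e^{o(R)}\). For a second cut, marked by primes,
\begin{equation}\label{eq:move}
 w:=Y^{-1}Y'=U\,D(Rv)\,U'^{-1},\qquad v=u'-u.
\end{equation}
If \(v\in\ap\), we call the two cuts a \emph{move} with vector \(v\). In that
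case \(\kappa(w)=Rv+o(R)\), so \((Y,w)\) and \((w,Z')\) are \(o(R)\)-aligned. By
Lemma~\ref{lem:flat}, each of \(Y'\) and \(Z\) determines \(w\) up to
\(e^{o(R)}\) possibilities.

Both \(g=Z\) and \(g=w\) equal \(UD(\kappa(g))\) times a matrix of norm
\(e^{o(R)}\). For these elements,
\begin{equation}\label{eq:frame}
 \begin{aligned}
 d(p(g),U[e_1])&\le e^{-\alpha(g)+o(R)},\\
 d(\ell(g),U[e_1,e_2])&\le e^{-\beta(g)+o(R)}.
 \end{aligned}
\end{equation}
In the same way, \(d(p(Y^{-1}),U[e_3])\le e^{-\beta(Y)+o(R)}\).

\begin{lemma}\label{lem:values}
For every move, \(w\) likely belongs to a deterministic set of at most
\(e^{h(L'-L)+o(R)}\) elements. In particular, two cuts with the same position
satisfy \(L'=L+o(R)\).
\end{lemma}

\begin{proof}
Let \(m'(w)\) be the weight of the values of \(Z\) compatible with \(w\). Then
\(\sum_wm'(w)\le e^{o(R)}\), and by \eqref{eq:product} the pair \((y,w)\) has
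probability at most \(e^{o(R)}m(y)m'(w)\). On the other hand, the sum of
\(m(yw)\) over all possible pairs is at most \(e^{o(R)}\). So the realized pair
likely has probability at least \(e^{-o(R)}m(yw)\). For such a pair,
\(m'(w)\ge e^{-h(L'-L)-o(R)}\), which proves the first assertion. Since the set
is nonempty, \(L'-L\ge-o(R)\). If \(u=u'\), exchange the two cuts.
\end{proof}

\subsection*{Exponents of flags}
Fix \(\tau_0>0\). Below, \(\delta\) denotes \(e^{-\tau R}\) for a fixed
\(\tau\in(0,\tau_0]\). Let \(\zeta\) be a random point, line or flag. We say
that \(\zeta\) has \emph{exponent \(t\) given \(w\)} if, for every \(\tau\) and
\(t'<t\), the event \(\zeta\notin E(w)\) is likely whenever each \(E(w)\) is a
union of at most \(\delta^{-t'}\) balls of radius \(\delta\). When the sets do
not depend on \(w\), we omit the words ``given \(w\)''.

Equivalently, there is a likely event \(\mathcal E\), determined by
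\((\zeta,w)\), such that all balls \(B\) of radius \(r\ge e^{-\tau_0R}\) satisfy
\begin{equation}\label{eq:frostman}
 \Pr(\mathcal E\cap\{\zeta\in B\}\mid w)\le e^{o(R)}r^t .
\end{equation}
To obtain \(\mathcal E\), discard the \(\delta\)-cells of conditional
probability above \(\delta^{t'}\) for \(\tau\) in a finite grid. Then refine the
grid and let \(t'\uparrow t\) slowly. The converse is a union bound.

A \emph{ray} of direction \(\lambda\in\ap\setminus\{0\}\) is a family of cuts
\((Y_t,Z_t)\), indexed by an open half-line, with positions \(u+t\lambda\),
times \(L+tR\), and \(|Y_t^{-1}Y_{t'}|=|t'-t|R+o(R)\). A cut on a ray is
\emph{inner} if it is sufficiently far from the endpoint in terms of \(\lambda\)
and \(\tau_0\).

\begin{lemma}\label{lem:avoid}
There is \(t_0\in(0,1)\), depending on \(\lambda\) but not on \(\tau_0\), with
the following property at every inner cut.
\begin{enumerate}
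\item If \(\alpha(\lambda)>0\), the values \(z\) of \(Z\) with \(p(z)\) within
\(\delta\) of a given line have weight at most \(\delta^{t_0}e^{o(R)}\). So do
the values \(y\) of \(Y\) with \(\ell(y^{-1})\) passing within \(\delta\) of a
given point.
\item If \(\beta(\lambda)>0\), the dual statements hold for \(\ell(z)\) and
\(p(y^{-1})\).
\end{enumerate}
In either case \(p(Z)\) and \(\ell(Z)\) have exponent \(t_0\).
\end{lemma}

\begin{proof}
For (1), move forward along the ray by the parameter \(2\tau/\alpha(\lambda)\).
Then \(Z=wZ'\) and \(m(Z)=e^{o(R)}m(w)m(Z')\). By \eqref{eq:frame}, \(p(Z)\) and
\(p(w)\) are within \(\delta^{2-o(1)}\) of each other. If \(p(Z)\) is within
\(\delta\) of the line \(\ker\xi\), it follows that
\[
 \|\xi w\|\le3\delta\|w\|\le e^{-\alpha(\lambda)|w|/3}\|w\|.
\]
Apply Lemma~\ref{lem:deviation}(1) and sum over \(Z'\). For \(Y^{-1}\), move
backward and use the version of that lemma for \(w^{\mathsf T}\). Duality gives
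(2). The last assertion follows because \(p(Z)\in\ell(Z)\).
\end{proof}

The next two lemmas concern a move with vector \((0,\sigma)\), where
\(\sigma\ge\tau_0\).

\begin{lemma}\label{lem:project}
Suppose that the move ends at an inner cut and that
\(\alpha(Z)\ge\tau_0R-o(R)\). If \(p(Z')\) has exponent \(t\), then \(p(Z)\) has
exponent \(t/2\) given \(w\).
\end{lemma}

\begin{proof}
Put \(q=p(Y'^{-1})\), and represent projective points by unit vectors. We have
\(\alpha(Z')=\alpha(Z)+o(R)\) and \(\beta(Y')\ge\sigma R-o(R)\). Thus
\(p(Z)\), \(p(Z')\) and \(q\) are within \(\delta^{1-o(1)}\) of \(U[e_1]\),
\(U'[e_1]\) and \(U'[e_3]\), respectively.

Consider a second element of \(\mathcal X\), marked by tildes, with the same
\((Y',w)\) and with \(d(p(Z),p(\tilde Z))\le2\delta\). By \eqref{eq:move}, the
matrices \(U^{-1}\tilde U\) and \(U'^{-1}\tilde U'\) are conjugate by
\(D(0,\sigma R)\). The first two diagonal entries of this matrix are equal, so
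the two \((2,1)\) entries agree. The first has modulus at most
\(\delta^{1-o(1)}\), and the second is \(\det(U'e_1,\tilde U'e_1,U'e_3)\).
Hence
\begin{equation}\label{eq:tube}
 |\det(p(Z'),p(\tilde Z'),q)|\le\delta^{1-o(1)}.
\end{equation}

Now take two copies of \(X\) that share \(Z'\) and are conditionally independent
given \(Z'\). It is likely that \(Z'\) takes a value \(z\) of probability at
least \(e^{-o(R)}m(z)\). For these values \eqref{eq:product} gives
\begin{equation}\label{eq:triple}
 \begin{aligned}
 \Pr(Y_1'=y_1,\ Y_2'=y_2,\ Z'=z)&\le e^{o(R)}m(y_1)m(y_2)\Pr(Z'=z)\\
 &\le e^{o(R)}m(y_1)m(y_2)m(z).
 \end{aligned}
\end{equation}
For fixed \(\eps\in(0,1)\), we claim that likely
\begin{equation}\label{eq:triangle}
 |\det(p(Z'),q_1,q_2)|\ge c\delta^{2\eps}.
\end{equation}
Use \eqref{eq:triple} and Lemma~\ref{lem:avoid} at scale \(\delta^\eps\). If
\(\beta(\lambda)>0\), then \(q_1\) stays away from \(p(Z')\), and \(q_2\) stays
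away from the line through them. If \(\alpha(\lambda)>0\), then
\(\ell(Y_1'^{-1})\), which contains \(q_1\), stays away from \(q_2\), and
\(p(Z')\) stays away from the line through \(q_1,q_2\). This proves the claim.

Let each \(E(w)\) be a union of at most \(\delta^{-s}\) balls of radius
\(\delta\), where \(s<t/2\). Suppose that both copies satisfy \(p(Z)\in E(w)\)
and that \eqref{eq:triangle} holds. Given \((y_1,y_2)\), there are at most
\(\delta^{-2s-o(1)}\) choices for \(w_1,w_2\) and the two balls. For each
choice, \eqref{eq:tube}, \eqref{eq:triangle} and Cramer's rule confine \(p(Z')\)
to a set of diameter \(\delta^{1-2\eps-o(1)}\). So \(p(Z')\) lies in one of
\(\delta^{-2s-4\eps-o(1)}\) balls of radius \(\delta\) determined by
\((y_1,y_2)\). The Cauchy--Schwarz inequality, the first line of
\eqref{eq:triple}, and \eqref{eq:frostman} give
\[
 \Pr\bigl(p(Z)\in E(w)\bigr)^2\le o(1)+\delta^{t-2s-4\eps-o(1)}.
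\]
This tends to zero when \(\eps\) is small.
\end{proof}

We now state the estimate of Ren and Wang. A \emph{\((\delta,s,K)\)-set} is a
nonempty family of dyadic \(\delta\)-squares of which every ball of radius
\(r\ge\delta\) meets a proportion at most \(Kr^s\). For \(\delta\)-tubes, the
definition is applied in slope--intercept coordinates. Let \(s\in(0,1]\),
\(t\in(0,2]\) and \(\eps>0\), and put
\[
 \gamma(s,t)=\min\{s+t,\ (3s+t)/2,\ s+1\}.
\]
There is \(\eta>0\) such that the following holds for small \(\delta\). Suppose
each tube in a \((\delta,t,\delta^{-\eta})\)-set of tubes meets all members of
some \((\delta,s,\delta^{-\eta})\)-set of squares in the unit square. Then there
are at least \(\delta^{-\gamma(s,t)+\eps}\) squares in total. This is
\cite[Theorem~4.1]{RW}, in the dual form recorded in \cite[Theorem~3.6]{OPP}.

\begin{lemma}\label{lem:incidence}
Suppose that \(\ell(Z)\) has exponent \(t\in(0,2]\) and that \(p(Z)\) has
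exponent \(s\in(0,1]\) given \(w\). Then \(p(Z)\) has exponent \(\gamma(s,t)\),
and the flag of \(Z\) has exponent \(s+t\).
\end{lemma}

\begin{proof}
By \eqref{eq:frame}, the lines \(\ell(Z)\) and \(\ell(w)\) are within some
dyadic distance \(\delta'=\delta^{1-o(1)}\ge\delta\). Suppose that \(p(Z)\)
belongs to a set \(E\) with probability bounded below along a subsequence.
Intersect this event with the two events supplied by \eqref{eq:frostman}, and
restrict the flag to one of finitely many affine charts. The resulting event
\(\mathcal G\) still has probability at least some \(c>0\).

Keep the \(w\) with \(\Pr(\mathcal G\mid w)\ge c/2\). They carry mass at least
\(c/2\) of \(\mathcal G\), and the image of this mass under \(w\mapsto\ell(w)\)
satisfies the bound in \eqref{eq:frostman} with exponent \(t\). For each such
\(w\), the conditional law of \(p(Z)\) on \(\mathcal G\) satisfies that bound
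with exponent \(s\). It is carried by the points of \(E\) within \(\delta'\) of
\(\ell(w)\). For each of these measures, retain \(\delta'\)-cells of comparable
mass, at the cost of a logarithmic factor. We obtain a
\((\delta',t,\delta^{-o(1)})\)-set of tubes, each with a
\((\delta',s,\delta^{-o(1)})\)-set of squares within \(C\delta'\) of \(E\).
Hence at least \(\delta^{-\gamma(s,t)+o(1)}\) balls of radius \(\delta\) are
needed to cover \(E\).

For the second assertion, take \(\delta^{-s-t+3\eps}\) balls of radius
\(\delta\) in the flag manifold. Call a \(\delta\)-cell of lines heavy if more
than \(\delta^{-s+\eps}\) of the balls contain a flag whose line is within
\(\delta'\) of the cell. At most \(\delta^{-t+2\eps-o(1)}\) cells are heavy, so
\(\ell(w)\) likely avoids them. When it does, a flag in one of the balls has its
point in one of \(C\delta^{-s+\eps}\) balls determined by \(w\). This has
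probability \(o(1)\).
\end{proof}

\begin{proposition}\label{prop:parallel}
For each \(\lambda\in\ap\setminus\{0\}\) and \(\eta>0\) there is \(n\),
independent of \(\mathcal X\) and \(\tau_0\), with the following property.
Suppose that \(2n+1\) rays of direction \(\lambda\), all unbounded on the same
side, lie on lines at mutual distances at least \(\tau_0\). Then every move that
starts far enough along the middle ray and has \(0<J(v)\le2\tau_0\) satisfies
\begin{equation}\label{eq:length}
 h(L'-L)\ge(1-\eta)RJ(v)-o(R).
\end{equation}
\end{proposition}

\begin{proof}
Put \(t_{j+1}=\min\{3t_j/2,\,1+t_j/2\}\), with \(t_0\) from
Lemma~\ref{lem:avoid}. Then \(t_j\uparrow2\). We claim that \(p(Z)\) and
\(\ell(Z)\) have exponent \(t_j\) far enough along every ray that has at least
\(j\) of the lines on each side. The case \(j=0\) is Lemma~\ref{lem:avoid}.

Take a cut far along a ray with \(j+1\) lines on each side. It admits moves with
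vectors \((\sigma_1,0)\) and \((0,\sigma_2)\), where
\(\sigma_1,\sigma_2\ge\tau_0\). Each ends on a neighboring ray, or on the same
ray if it is parallel to \(\lambda\). In particular,
\(\alpha(Z),\beta(Z)\ge\tau_0R-o(R)\). Let \(t\in[t_0,2]\) be the largest common
exponent of \(p(Z)\) and \(\ell(Z)\), and put \(s=t_j/2\). Apply
Lemmas~\ref{lem:project} and~\ref{lem:incidence} to the second move, and their
duals to the first. We obtain \(t\ge\gamma(s,t)\). Since \(s>0\), this forces
\(t\ge\min\{3s,s+1\}=t_{j+1}\), which proves the claim. By
Lemma~\ref{lem:incidence}, for large \(n\) the flag of \(Z\) has exponent
\(3-2\eta\) far along the middle ray.

Now consider a move as in the statement, and take \(\tau=J(v)/2\). If \(Z\) and
\(\tilde Z\) have the same \(w\), then Lemma~\ref{lem:flat} shows that the
rotation \(k=k_Z^{-1}k_{\tilde Z}\) satisfies
\(\|D(Rv)^{-1}kD(Rv)\|\le e^{o(R)}\). Up to factors \(e^{o(R)}\), therefore,
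\[
 |k_{21}|\le e^{-R\alpha(v)},\qquad |k_{32}|\le e^{-R\beta(v)},\qquad
 |k_{31}|\le\delta.
\]
The same bounds hold on the \(\delta\)-neighborhood of this set of rotations.
Integrating over the first column and then the second bounds its Haar measure by
\(e^{-RJ(v)+o(R)}\). By Lemma~\ref{lem:values}, the flag of \(Z\) thus likely
lies in a union of
\[
 \delta^{-3}\exp\bigl(h(L'-L)-RJ(v)+o(R)\bigr)
\]
balls of radius \(\delta\). This number must be at least
\(\delta^{-3+2\eta+o(1)}\), which gives \eqref{eq:length}.
\end{proof}

\section{Counting corners}\label{sec:count}

Suppose that two maximal measures have different Lyapunov vectors
\(\lambda_1,\lambda_2\). We will show that
\begin{equation}\label{eq:goal}
 J(\lambda_1)=J(\lambda_2)=h.
\end{equation}

\subsection{Elements with many factorizations}
For large \(N\), let \(A^1,\ldots,A^4\) be the sets of
Lemma~\ref{lem:straight}, taken alternately for the two measures. For each pair
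\((y,g)\), fix \(f=f(y,g)\) as in the last assertion of
Lemma~\ref{lem:connect}. Put \(G_1=A^1\). Call \((y,g)\in G_j\times A^{j+1}\)
\emph{admissible} if
\[
 |y|+|g|\le|yfg|+\log^2N,
\]
and let \(G_{j+1}\) consist of the products \(yfg\) of admissible pairs. The
\emph{corner} of such a factorization is \(\kappa(y)\).

By Lemma~\ref{lem:flat}, only boundedly many pairs with a given product have
their corner in a given unit square. So each product arises from at most
\(CN^2\log^4N\) pairs. Together with Lemma~\ref{lem:weight}, this shows that the
inadmissible pairs have total weight \(\sum m(y)m(g)=o(1)\).

Since \(m(G_1)\ge cN\) and \(m(G_4)\le CN^2\log^4N\), there is a least
\(j\le3\) with
\[
 m(G_{j+1})\le N^{1/2}m(G_j).
\]
Its minimality gives \(m(G_j)\ge1\). Pass to a sequence of \(N\) on which \(j\)
is constant. Let \(\lambda,\lambda'\) be the Lyapunov vectors attached to
\(A^j,A^{j+1}\). If \(r(x)\) counts the admissible factorizations of
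\(x\in G_{j+1}\), then
\[
 \sum_xr(x)m(x)\ge c\bigl(m(G_j)m(A^{j+1})-1\bigr)\ge cN\,m(G_j).
\]
The terms with \(r(x)<N^{2/5}\) contribute at most \(N^{9/10}m(G_j)\). Hence
the elements with \(r(x)\ge N^{2/5}\) have weight at least \(N^{-2}\).

Fix a large integer \(M\) and one of these elements. Consider the nested square
grids whose side lengths are the powers of \(M\) in \([N^{1/20},N^{19/20}]\).
Suppose that each square contained fewer than \(M^{1/5}\) squares of the next
finer grid occupied by corners. Counting at the coarsest scale, through the
intermediate scales, and within the finest squares would give
\[
 r(x)\le C_M\,(N^{1/10}\log^4N)\,N^{9/50}\,N^{1/10}<N^{2/5}
\]
for large \(N\). So there is a power \(R\) of \(M\) in this range for which
\(x\) has \(Q=\lceil M^{1/5}/4\rceil\) corners
\(\kappa(y_1),\ldots,\kappa(y_Q)\) with mutual distances in \([R,2MR]\).

\subsection{Rays at the corners}
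Fix \(R\), the lengths \(|x|\) and \(L_i=|y_i|\), and the integer parts of
\(\kappa(x)\) and \(\kappa(y_i)\). There are polynomially many choices in \(N\).
One of them leaves a set \(\mathcal X\) of weight at least
\(N^{-C_M}=e^{-o(R)}\). Along a subsequence,
\[
 \kappa(y_i)=v_R+Ru_i+o(R),\qquad 1\le|u_i-u_k|\le2M\quad(i\ne k),
\]
for constant vectors \(u_1,\ldots,u_Q\). We are now in the setting of
Section~\ref{sec:flags}.

The \(i\)th factorization, together with an admissible factorization of \(y_i\)
if \(j>1\), expresses \(x\) as \(y_0g_0fg\) with \(g_0\in A^j\) and
\(g\in A^{j+1}\). This word is geodesic up to \(O(\log^2N)=o(R)\). For \(t>0\),
split it \(\lfloor tR\rfloor\) letters before the end of \(g_0\), or
\(\lfloor tR\rfloor\) letters after the start of \(g\).
Lemma~\ref{lem:straight} and the rule for changing brackets show that these
splittings are cuts. They form an \emph{incoming} and an \emph{outgoing} ray,
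with positions and times
\[
 (u_i-t\lambda,\ L_i-tR)\qquad\text{and}\qquad(u_i+t\lambda',\ L_i+tR).
\]

\subsection{Comparing lengths}
Suppose that \(J(\lambda)>h\), and choose \(\eta>0\) with
\(h<(1-\eta)J(\lambda)\). Take \(n\) as in Proposition~\ref{prop:parallel} for
both \(\lambda\) and \(\lambda'\). This \(n\) does not depend on \(M\).

If the incoming rays occupied \(2n+1\) distinct lines, we could take \(\tau_0\)
below their mutual distances. A short move along the middle ray would then
contradict \eqref{eq:length}. So at least \(Q/(2n)\) of the \(u_i\) lie on a
single line of direction \(\lambda\), and we keep only these. If
\(u_k=u_i+t\lambda\), the two incoming rays overlap, and Lemma~\ref{lem:values}
gives
\begin{equation}\label{eq:times}
 L_k=L_i+tR+o(R).
\end{equation}
If \(\lambda'=\theta\lambda\), the outgoing rays also overlap and give
\(L_k=L_i+tR/\theta+o(R)\). Then \(\theta=1\), which is excluded. Thus
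\(\lambda\) and \(\lambda'\) are linearly independent.

Call \(|t|\) the \emph{gap} between \(u_i\) and \(u_i+t\lambda\). Choose an
integer \(K\), depending only on \(\lambda,\lambda'\), such that corners with
gap at least \(Kt\) have outgoing lines at distance at least \(tJ(\lambda)/2\).
Let \(d_l\) be the least gap that remains after deleting \(2Knl\) corners from
each end. Any two gaps have ratio at most \(2M\), while the number of corners is
at least \(M^{1/5}/(8n)\). For large \(M\), some \(l\) therefore satisfies
\(d_{l+1}\le2d_l\).

Let \(u_k=u_i+t\lambda\) realize \(t=d_{l+1}\). Select \(u_i\) and every
\(2K\)th corner on either side of it, taking \(n\) on each side. The selected
corners have gaps at least \(2Kd_l\ge Kt\). Their outgoing rays satisfy the
hypotheses of Proposition~\ref{prop:parallel} with \(\tau_0=tJ(\lambda)/2\).
For large \(s\), consider the move from \(u_i+s\lambda'\) to \(u_k+s\lambda'\).
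Its vector is \(t\lambda\), and by \eqref{eq:times} its times differ by
\(tR+o(R)\). Now \eqref{eq:length} gives \(h\ge(1-\eta)J(\lambda)\), a
contradiction. In view of \eqref{eq:ruelle}, we conclude that \(J(\lambda)=h\).

Since we fixed \(|x|\) and \(\kappa(x)\) up to \(O(1)\), inversion takes cuts of
\(\mathcal X\) to cuts of \(\mathcal X^{-1}\). It exchanges incoming with
outgoing rays and \(\alpha\) with \(\beta\), and it preserves \(J\). The same
argument therefore gives \(J(\lambda')=h\). This establishes \eqref{eq:goal}.

\subsection{The law of large numbers}
Maximal measures exist by Lemma~\ref{lem:limit}. By \eqref{eq:ruelle} and
\eqref{eq:goal}, \(J(\lambda(\nu))\) has the same value \(2\chi\ge h\) for all
of them. If \(2\chi>h\), they all have the same vector \(\lambda\).

Suppose that the first estimate of the theorem fails for some \(\eps\). Then the
exceptional set has at least \(e^{hn-o(n)}\) elements along a sequence of \(n\).
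Fix their length, which must be \(n-o(n)\), and the integer part of \(\kappa\),
at polynomial cost. Along a subsequence \(\kappa(g)/n\to v\), where
\(|J(v)/2-\chi|\ge\eps\). But Lemma~\ref{lem:deviation}(2) gives
\(J(v)=2\chi\), a contradiction.

If \(2\chi>h\), the same reasoning shows that \(\kappa(g)/n\) concentrates
exponentially fast at \(\lambda\). Inversion preserves \(B_n\) and exchanges the
coordinates of \(\kappa\), so \(\lambda=(\chi/2,\chi/2)\). This is the second
assertion.

Finally, suppose that \(\Gamma\) is not a lattice. Quint~\cite{Quint2} proved
that the growth indicator of \(\Gamma\) is then at most \(J-\vartheta\), for a
linear form \(\vartheta\) that is positive on \(\ap\setminus\{0\}\). Thus, for
maximal \(\nu\), at most \(e^{n(J-\vartheta)(\lambda(\nu))+o(n)}\) elements have
\(\kappa(g)=n\lambda(\nu)+o(n)\). By \eqref{eq:typical}, \(h<2\chi\). The proof
of Theorem~\ref{thm:main} is complete.

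\end{document}
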